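\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate,geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\newtheorem*{example}{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\newcommand{\oV}{\overline V}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rd}{\,\mathrm d}

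\begin{document}

\title{Group algebras of higher rank lattices are just infinite}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Margulis' normal subgroup theorem from normal subgroups to ideals. Let $\Gamma$ be an irreducible lattice in a center free semisimple real Lie group of higher rank, and let $k$ be any field. We prove that every nonzero two-sided ideal of $k[\Gamma]$ has finite codimension. We derive dichotomies for arbitrary linear representations and arbitrary class functions of $\Gamma$, and we list all the ideals of $\C[\Gamma]$. Our key theorem says that a bi-invariant matroid on $\Gamma$ is either free or of finite rank. Its proof is a shortening argument along singular geodesics, which uses neither property (T) nor the factor theorem.
\end{abstract}

\maketitle

\section{Introduction and statements of the main results}

In this paper, a \emph{higher rank lattice} is an irreducible lattice $\Gamma$ in a connected semisimple real Lie group $G$ with trivial center, no compact factors and real rank at least two. Margulis' normal subgroup theorem \cite{Ma91} states that such a group is \emph{just infinite}: its non-trivial normal subgroups have finite index.

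This theorem has been strengthened by replacing normal subgroups with more general objects. Stabilizers of probability measure preserving actions were classified by Stuck and Zimmer \cite{SZ94} under a property (T) assumption, which Machado and Yifrach \cite{MY26} recently removed for lattices. Characters were studied in \cite{Be07,Pe14,DGGHL25}. The notion of charmenability, developed in \cite{BH21,BBHP22} and established for all higher rank arithmetic groups by Bader, Boutonnet and Houdayer \cite{BBH21}, deals with all positive definite functions. One of its consequences is that a nonamenable unitary representation of $\Gamma$ weakly contains the regular representation, and so is injective on the group algebra $\C[\Gamma]$.

All these results rely on positivity. They do not apply to representations that are not unitary, to ideals that are not self-adjoint, or to coefficients of positive characteristic. The goal of the present paper is to prove the normal subgroup theorem in that generality. An infinite dimensional algebra is called \emph{just infinite} if all its nonzero two-sided ideals have finite codimension.

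\begin{letterthm}\label{thm:A}
Let $\Gamma$ be a higher rank lattice and $k$ a field. Then the group algebra $k[\Gamma]$ is just infinite.
\end{letterthm}

A just infinite group need not have a just infinite group algebra. We refer to \cite{Pa77} for ideals in group algebras and to \cite{GMR18} for just infinite group algebras and $\mathrm C^*$-algebras. To our knowledge, Theorem \ref{thm:A} is new even for $k=\C$.

\begin{example}
Theorem \ref{thm:A} applies to $\PSL_d(\Z)$ for $d\geq3$. It also applies to the uniform irreducible lattices of $\PSL_2(\R)\times\PSL_2(\R)$, which have neither property (T) nor non-trivial unipotent elements. If $\gamma\in\Gamma$ has infinite order and $n\geq1$, the quotient of $k[\Gamma]$ by the single relation $(\gamma-1)^n=0$ is finite dimensional. For $n=1$, this is the normal subgroup theorem.
\end{example}

Our second result consists of algebraic counterparts of the known dichotomies for unitary representations and characters. No continuity, boundedness or positivity is assumed.

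\begin{letterthm}\label{thm:B}
Let $\Gamma$ be a higher rank lattice and $k$ a field.
\begin{enumerate}[\rm(i)]
\item Let $\pi$ be a representation of $\Gamma$ on any $k$-vector space. Either the operators $\pi(\gamma)$, $\gamma\in\Gamma$, are linearly independent, or they span a finite dimensional algebra.
\item Let $\varphi:\Gamma\to k$ be conjugation invariant. Either the translates $\varphi(\gamma\,\cdot\,)$, $\gamma\in\Gamma$, are linearly independent, or they span a finite dimensional space. In the second case, if $k=\C$, then $\varphi$ is a linear combination of traces of finite dimensional irreducible representations.
\item The nonzero two-sided ideals of $\C[\Gamma]$ are exactly the finite intersections of kernels of finite dimensional irreducible representations.
\end{enumerate}
\end{letterthm}

The proof only uses the formal properties of linear dependence, so we work with matroids.

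\begin{defn*}
A \emph{matroid} on $\Gamma$ is a finitary closure operator $E\mapsto\cl(E)$ on the subsets of $\Gamma$ with the exchange property. It is \emph{bi-invariant} if $\cl(\gamma E\gamma')=\gamma\cl(E)\gamma'$ for all $\gamma,\gamma'\in\Gamma$ and $E\subset\Gamma$. It is \emph{free} if $\cl(E)=E$ for every $E$. It has \emph{finite rank} if $\cl(E)=\Gamma$ for some finite set $E$.
\end{defn*}

A normal subgroup $N\lhd\Gamma$ gives the bi-invariant matroid $\cl(E)=EN$. An ideal $I\subset k[\Gamma]$ gives the bi-invariant matroid of linear dependence modulo $I$.

\begin{letterthm}\label{thm:C}
Every bi-invariant matroid on a higher rank lattice is either free or of finite rank.
\end{letterthm}

The restriction to real Lie groups cannot simply be dropped. The group $\PSL_3(\F_p[t])$ is charfinite by \cite{BBH21}, but its group algebra over $\F_p$ is not just infinite (see Remark \ref{rem:charp}). We do not treat lattices over non-Archimedean fields.

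Let us outline the proof of Theorem \ref{thm:C}. The \emph{degree} of $\gamma\in\Gamma$ is the least $n$ such that $\gamma$ depends on the ball of radius $n$. It suffices to show that the degree is sublinear in the word length. A relation expresses the identity in terms of other elements, and inserting it into a long word changes the Cartan projection of that word. We first show that from one arbitrary relation one can build relations which move the Cartan projection in a prescribed coordinate direction. This rests on a pigeonhole argument and on continuous deformations of flags. We then insert these relations along a typical singular geodesic, so as to shorten it by a definite proportion while keeping it singular. By Ratner's theorems, the degree grows no faster along the new geodesic than along a typical one. This forces the typical growth rate to vanish. Finally, we pass from typical elements to all elements.

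Solving a relation for its extreme term is a classical device, used by Bergman \cite{Ber71} and Bieri--Strebel \cite{BS80} for abelian groups and by Delzant \cite{De97} for hyperbolic groups. Comparing exponents by averaging over centralizers is an idea of Brown, Fisher and Hurtado \cite{BFH22}. For uniform lattices, the only results from dynamics that we need are the ergodic theorems, mixing and the theory of unipotent flows. For non-uniform lattices we also quote \cite{LMR00} and, in the last step, a theorem from \cite{BFH21}.

Section \ref{sec:prelim} contains preliminaries. We construct the relations in Section \ref{sec:relations} and prove that the degree is sublinear in Section \ref{sec:growth}. Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C} are proved in Section \ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

We fix a higher rank lattice $\Gamma<G$ and a finite symmetric generating set. We denote by $|\gamma|$ the word length and by $\Gamma_n$ the ball of radius $n$. We put $X=\Gamma\backslash G$, with its invariant probability measure $m$. We use three standard consequences of irreducibility:
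\begin{itemize}
\item $\Gamma G_1$ is dense in $G$ for every non-trivial connected normal subgroup $G_1\lhd G$;
\item the projection of $\Gamma$ to each simple factor is injective;
\item unbounded one-parameter subgroups of $G$ are mixing on $(X,m)$ \cite[Chapter 2]{Zi84}.
\end{itemize}

\subsection{Bi-invariant matroids}

We denote by $\rk$ the rank function of a matroid. A \emph{circuit} is a minimal dependent set. It is finite, and each of its elements lies in the closure of the others. A finite set whose cardinality exceeds its rank contains a circuit.

Consider a bi-invariant matroid on $\Gamma$ and subsets $E,E'\subset\Gamma$. Right invariance gives $\cl(E)E'\subset\cl(EE')$. Left invariance then gives
\begin{equation}\label{eq:mult}
\cl(E)\cl(E')\subset\cl(EE'),\qquad\text{hence}\qquad\rk(EE')\leq\rk(E)\rk(E').
\end{equation}
A \emph{length function} is a map $f:\Gamma\to[0,\infty)$ with $f(e)=0$ and $f(\gamma\gamma')\leq f(\gamma)+f(\gamma')$. We do not require it to be symmetric. By \eqref{eq:mult}, the \emph{degree}
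\[\deg(\gamma)=\min\{n\geq0\mid\gamma\in\cl(\Gamma_n)\}\]
is a length function. It also satisfies, for every nonempty finite set $E$,
\begin{equation}\label{eq:max}
\gamma\in\cl(E)\quad\Longrightarrow\quad\deg(\gamma)\leq\max_{h\in E}\deg(h).
\end{equation}

\subsection{Structure of semisimple groups}\label{sec:structure}

We refer to \cite{BQ16} for the following facts. Fix a maximal compact subgroup $K<G$, a compatible Cartan subspace $\fa\subset\fg$ and a Weyl chamber, with set of simple roots $\Delta$. Put $A=\exp\fa$ and $M=Z_K(A)$. For a root $\alpha$, let $U_\alpha$ be the root group, with Lie algebra $\fg_\alpha+\fg_{2\alpha}$. Let $V$ and $\oV$ be generated by the positive and negative root groups. On the big cell $\Omega=\oV MAV$, which is open and dense, we define
\[\beta:\Omega\to\fa,\qquad\beta(\bar u\,\mu\,e^{y}u)=y\quad(\bar u\in\oV,\ \mu\in M,\ y\in\fa,\ u\in V).\]

For $\alpha\in\Delta$, let $\pi_\alpha$ be the associated Tits representation. It is an irreducible representation on a Euclidean space, on which $A$ acts by symmetric operators. Its highest weight $\chi_\alpha$ has a one dimensional weight space, spanned by a unit vector $\xi_\alpha$. The stabilizer of this line is the maximal parabolic subgroup $P_\alpha$ that does not contain $U_{-\alpha}$. The group $U_{-\alpha}$ fixes $\xi_{\alpha'}$ for $\alpha'\neq\alpha$. Put $\psi_\alpha(g)=\langle\pi_\alpha(g)\xi_\alpha,\xi_\alpha\rangle$. Then $\Omega$ is the set where no $\psi_\alpha$ vanishes, and
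\begin{equation}\label{eq:minor}
\chi_\alpha(\beta(g))=\log|\psi_\alpha(g)|\qquad(g\in\Omega).
\end{equation}
If $b_0$ lies in the open Weyl chamber, then $e^{-T\chi_\alpha(b_0)}\pi_\alpha(e^{Tb_0})$ converges to the orthogonal projection onto $\R\xi_\alpha$ as $T\to\infty$. The $\chi_\alpha$ form a basis of $\fa^*$. We endow $\fa$ with the Euclidean structure for which they are orthonormal coordinates.

We call a nonzero vector $b\in\fa$ \emph{singular} if it spans an extreme ray of some closed Weyl chamber. Let $L_b$ be its centralizer in $G$, and let $S_b$ be generated by the $U_\alpha$ with $\alpha(b)=0$. Since the rank is at least two, $S_b$ is a \emph{non-trivial} connected semisimple group without compact factors. It is normal in $L_b$, and $L_b=S_bM\exp(\R b)$.

Assume that $b$ is dominant. Let $V_b\subset V$ and $\oV_b\subset\oV$ be the unipotent radicals of the two parabolic subgroups with Levi factor $L_b$. As $t\to+\infty$, we have $e^{-tb}ue^{tb}\to e$ for $u\in V_b$ and $e^{tb}\bar ue^{-tb}\to e$ for $\bar u\in\oV_b$. The convergence is exponentially fast, uniformly on compact sets. The open set $\Omega_b=\oV_bL_bV_b$ contains $\Omega$, and we denote by $\ell:\Omega_b\to L_b$ the middle component.

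We denote by $\kappa:L_b\to\fa$ the Cartan projection of the reductive group $L_b$. It is proper and satisfies $\kappa(ze^{tb})=\kappa(z)+tb$. Moreover, $\|\kappa(z'zz'')-\kappa(z)\|\to0$ as $z',z''\to e$, uniformly in $z$.

\subsection{Exponents of a length function}\label{sec:exponents}

Let $f$ be a length function and $d_G$ a left invariant Riemannian distance on $G$. The word metric of $\Gamma$ is quasi-isometric to $d_G$; in the non-uniform case, this is the main result of \cite{LMR00}. After rescaling $d_G$, we may assume that $f(\gamma)\leq d_G(e,\gamma)$ for all $\gamma\in\Gamma$. Define
\[d(g,g')=\min\Big\{d_G(g,g'),\ \inf_{\gamma,\gamma'\in\Gamma}\big(d_G(g,\gamma)+f(\gamma^{-1}\gamma')+d_G(\gamma',g')\big)\Big\}.\]
This function is $\Gamma$-invariant and satisfies the triangle inequality. We have $d\leq d_G$ and $d(\gamma,\gamma')=f(\gamma^{-1}\gamma')$. For $x=\Gamma g\in X$ and $h\in G$, put $F(x,h)=d(g,gh)$. Then $F$ is continuous, and
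\[F(x,hh')\leq F(x,h)+F(xh,h'),\qquad 0\leq F(x,h)\leq d_G(e,h).\]
For $b\in\fa$ and an $\exp(\R b)$-invariant probability measure $\nu$ on $X$, the \emph{exponent} is
\[\lambda(\nu,b)=\lim_{t\to+\infty}\frac1t\int F(x,e^{tb})\rd\nu(x)=\inf_{t>0}\frac1t\int F(x,e^{tb})\rd\nu(x).\]
If $\nu$ is $A$-invariant, then $\lambda(\nu,\cdot)$ is nonnegative, subadditive and positively homogeneous on $\fa$. Below, measures converge in the weak sense, and limits are probability measures.

\begin{lem}\label{lem:usc}
Let $b\in\fa$, and let $\nu$ be an $\exp(\R b)$-invariant probability measure.
\begin{enumerate}[\rm(i)]
\item If the $\mu_n$ are compactly supported probability measures on the centralizer of $b$ and $\nu*\mu_n\to\nu'$, then $\lambda(\nu',b)\geq\lambda(\nu,b)$.
\item If $t_n\to\infty$ and $\frac1{t_n}\int_0^{t_n}\delta_{x_ne^{sb}}\rd s\to\nu$, then $\limsup_nF(x_n,e^{t_nb})/t_n\leq\lambda(\nu,b)$.
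\end{enumerate}
\end{lem}

\begin{proof}
(i) If $z$ centralizes $b$, then $|F(xz,e^{tb})-F(x,e^{tb})|\leq2d_G(e,z)$. So $\lambda(\nu*\mu_n,b)=\lambda(\nu,b)$. Being an infimum of continuous functionals, $\lambda(\cdot,b)$ is upper semicontinuous.

(ii) For $T>0$, subadditivity gives $F(x,e^{tb})\leq\frac1T\int_0^tF(xe^{sb},e^{Tb})\rd s+O(T)$. Divide by $t$, pass to the limit, and take the infimum over $T$.
\end{proof}

\subsection{Unipotent dynamics}

Let $\mathscr H$ be the family of closed connected subgroups $H<G$ such that $H\cap\Gamma$ is a lattice in $H$ with the same Zariski closure as $H$. For $H\in\mathscr H$, let $p_H\in\bigwedge^{\dim H}\mathfrak h\subset\bigwedge\fg$ be the vector, defined up to sign, for which $H\cap\Gamma$ has covolume one. We use the following results of Ratner \cite{Ra91}, Dani--Margulis \cite{DM93} and Shah \cite{Sh94}.

\begin{thm}\label{thm:ratner}
The family $\mathscr H$ is countable, and $\Gamma p_H$ is closed and discrete for every $H\in\mathscr H$. Let $S<G$ be a connected semisimple subgroup without compact factors.
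\begin{enumerate}[\rm(i)]
\item For $x=\Gamma g$, there is a smallest $H_g\in\mathscr H$ containing $gSg^{-1}$, and $\overline{xS}=\Gamma\backslash\Gamma H_gg$. We denote by $\eta_x$ the homogeneous probability measure on this set.
\item There are compactly supported probability measures $\mu_n$ on $S$ such that $\delta_x*\mu_n\to\eta_x$ for every $x\in X$.
\end{enumerate}
\end{thm}

For a probability measure $\nu$ on $X$, put $\nu^S=\int\eta_x\rd\nu(x)$. If $b$ is singular and $\nu$ is $\exp(\R b)$-invariant, then Lemma \ref{lem:usc}(i) gives
\begin{equation}\label{eq:average}
\lambda(\nu,b)\leq\lambda(\nu^{S_b},b).
\end{equation}

\begin{lem}\label{lem:nonsingular}
Let $b$ be singular and $\nu$ an $\exp(\R b)$-invariant probability measure. Assume that $\nu(Y)=0$ for every proper closed $L_b$-invariant subset $Y\subset X$. Then $\lambda(\nu,b)\leq\lambda(m,b)$.
\end{lem}

\begin{proof}
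Put $S=S_b$. By \eqref{eq:average}, it suffices to show that $H_g=G$ for $\nu$-almost every $\Gamma g$.

For $\gamma\in\Gamma$ and $z\in L_b$, we have $H_{\gamma gz}=\gamma H_g\gamma^{-1}$. So $w(\Gamma g)=\pm g^{-1}p_{H_g}$ defines a Borel map on $X$, with $w(xe^{tb})=e^{-tb}w(x)$. The vector $w(x)$ is fixed by $S$. Since $e^b$ is diagonalizable with positive eigenvalues, Poincar\'e recurrence shows that $w(x)$ is also fixed by $\exp(\R b)$ for $\nu$-almost every $x$.

Let $W\subset\bigwedge\fg$ be the subspace of vectors fixed by $S\exp(\R b)$, and $W_R$ its closed ball of radius $R$ for a $K$-invariant norm. Then $W_R$ is $L_b$-invariant. Since $\Gamma p_H$ is closed and discrete,
\[Y(H,R)=\{\Gamma g\mid g^{-1}\Gamma p_H\cap W_R\neq\emptyset\}\]
is closed and $L_b$-invariant. Up to a $\nu$-null set, the points $\Gamma g$ with $H_g\neq G$ are covered by countably many sets $Y(H,R)$, where $H\neq G$ contains a conjugate of $S$.

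It remains to see that these sets are proper. If $Y(H,R)=X$, then by Baire's theorem and analyticity, $g^{-1}p_H\in W$ for all $g\in G$. So the normal subgroup $G_1$ generated by $S$ normalizes $H$. As $H$ contains a conjugate of $S$, it contains $G_1$. Then $\Gamma H$ is closed and dense, and $H=G$.
\end{proof}

\section{Relations with prescribed displacement}\label{sec:relations}

In this section, we fix a bi-invariant matroid on $\Gamma$ that is not free and satisfies $\cl(\emptyset)=\emptyset$. It has a circuit $E_0$, and $|E_0|\geq2$. We call a finite set $E\subset\Gamma$ a \emph{relation} if $e\in\cl(E)$. Relations are nonempty, and conjugates of relations are relations.

\subsection{Moving one coordinate}

The following proposition is the place where we use that the ground field of $G$ is $\R$.

\begin{prop}\label{prop:coordinate}
There are constants $0<\delta<D$ with the following property. For every $\alpha\in\Delta$, every sign $\varsigma\in\{\pm1\}$ and every $\eps>0$, there are $g\in G$ and a relation $E$ such that $g^{-1}Eg\subset\Omega$ and, for all $h\in E$,
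\[\delta\leq\varsigma\,\chi_\alpha(\beta(g^{-1}hg))\leq D,\qquad|\chi_{\alpha'}(\beta(g^{-1}hg))|\leq\eps\quad(\alpha'\neq\alpha).\]
\end{prop}

\begin{proof}
We may fix $\alpha$.

\medskip\noindent{\bf Claim.} There are $g_-,g_+\in G$ such that the elements $p_h=g_-^{-1}hg_+$, $h\in E_0$, lie in $\Omega$, and such that for $h\neq h'$ in $E_0$ the function $u\mapsto\psi_\alpha(p_hu)/\psi_\alpha(p_{h'}u)$ is nonconstant near the identity of $U_{-\alpha}$.

\medskip
Fix $h\neq h'$. The linear forms $\langle\pi_\alpha(g_-^{-1}h)\,\cdot\,,\xi_\alpha\rangle$ and $\langle\pi_\alpha(g_-^{-1}h')\,\cdot\,,\xi_\alpha\rangle$ are proportional only if $g_-^{-1}h'h^{-1}g_-$ lies in the parabolic subgroup opposite to $P_\alpha$. Since $h'h^{-1}$ is non-trivial in every simple factor, this fails for $g_-$ in a dense open set. For such $g_-$, irreducibility of $\pi_\alpha$ shows that the rational function
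\[g\mapsto\psi_\alpha(g_-^{-1}hg)/\psi_\alpha(g_-^{-1}h'g)\]
is nonconstant. It is right $P_\alpha$-invariant, and the Lie algebras of $P_\alpha$ and $U_{-\alpha}$ generate $\fg$. So its derivative along $U_{-\alpha}$ does not vanish identically, and is therefore nonzero on a dense open set of $g_+$. Intersecting finitely many dense open sets proves the claim.

\medskip
Put $q=|E_0|$ and choose $n$ such that
\begin{equation}\label{eq:pigeon}
q^n>(n+1)^q(q-1)^n.
\end{equation}
For $u_1,\dots,u_n\in U_{-\alpha}$ near the identity, $\mathbf h=(h_1,\dots,h_n)\in E_0^n$ and $\alpha'\in\Delta$, define
\[\Sigma_{\alpha'}(\mathbf h)=\sum_{j=1}^n\log|\psi_{\alpha'}(p_{h_j}u_j)|.\]
If $\mathbf h\neq\mathbf h'$, the claim shows that $\Sigma_\alpha(\mathbf h)-\Sigma_\alpha(\mathbf h')$ is a nonconstant analytic function of $(u_1,\dots,u_n)$. We may thus fix the $u_j$ so that $\Sigma_\alpha$ is injective on $E_0^n$. Choose $\delta$ and $D$ such that $\delta<|\Sigma_\alpha(\mathbf h)-\Sigma_\alpha(\mathbf h')|<D$ whenever $\mathbf h\neq\mathbf h'$. They do not depend on $\eps$.

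For $\alpha'\neq\alpha$, we have $\psi_{\alpha'}(pu_j)=\psi_{\alpha'}(p)$. So $\Sigma_{\alpha'}(\mathbf h)$ only depends on the number of occurrences of each letter in $\mathbf h$. By \eqref{eq:pigeon}, there is a set $\mathscr W\subset E_0^n$ with $|\mathscr W|>(q-1)^n$ on which all the $\Sigma_{\alpha'}$, $\alpha'\neq\alpha$, are constant.

Fix $b_0$ in the open Weyl chamber and a neighborhood $\mathscr U$ of $e$ in $G$. By mixing, for $T$ large there are $\gamma_1,\dots,\gamma_{n-1}\in\Gamma$ such that $r_j=(g_+u_j)^{-1}\gamma_jg_-$ lies in $\mathscr Ue^{Tb_0}\mathscr U$. Put
\[w(\mathbf h)=h_1\gamma_1h_2\cdots\gamma_{n-1}h_n\in\Gamma\]
and
\[p(\mathbf h)=g_-^{-1}w(\mathbf h)g_+u_n=(p_{h_1}u_1)\,r_1\,(p_{h_2}u_2)\cdots r_{n-1}\,(p_{h_n}u_n).\]
As $\mathscr U$ shrinks and $T\to\infty$, the operators $e^{-T\chi_{\alpha'}(b_0)}\pi_{\alpha'}(r_j)$ converge to the orthogonal projection onto $\R\xi_{\alpha'}$. By \eqref{eq:minor}, we eventually have $p(\mathbf h)\in\Omega$, and
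\begin{equation}\label{eq:limit}
\chi_{\alpha'}\big(\beta(p(\mathbf h))-\beta(p(\mathbf h'))\big)\longrightarrow\Sigma_{\alpha'}(\mathbf h)-\Sigma_{\alpha'}(\mathbf h')
\end{equation}
for all $\alpha'\in\Delta$ and $\mathbf h,\mathbf h'\in E_0^n$. In particular, $w$ is eventually injective.

By \eqref{eq:mult}, the set $E_0\gamma_1E_0\cdots\gamma_{n-1}E_0$ has rank at most $(q-1)^n$. Hence there is $\mathscr W'\subset\mathscr W$ such that $w(\mathscr W')$ is a circuit. Let $\mathbf h_0$ minimize $\varsigma\Sigma_\alpha$ on $\mathscr W'$. Then
\[E=\{w(\mathbf h_0)^{-1}w(\mathbf h)\mid\mathbf h\in\mathscr W'\setminus\{\mathbf h_0\}\}\]
is a relation. Write $p(\mathbf h_0)=\bar uzu$ with $\bar u\in\oV$, $z\in MA$ and $u\in V$, and put $g=g_+u_nu^{-1}$. We have
\[g^{-1}w(\mathbf h_0)^{-1}w(\mathbf h)g=z^{-1}\bar u^{-1}p(\mathbf h)u^{-1}.\]
This element lies in $\Omega$, and its image under $\beta$ is $\beta(p(\mathbf h))-\beta(p(\mathbf h_0))$. We conclude by \eqref{eq:limit}.
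\end{proof}

\subsection{Shortening in a singular direction}

Fix a singular vector $b$. Changing the Weyl chamber if necessary, we assume that it is dominant. We write $a_t=e^{tb}$ and $L=L_b$.

When a relation is inserted into a long segment of the flow $a_t$, the Levi components of its terms accumulate. The next proposition says that we can make them gain time along $a_t$ while they otherwise stay in a compact set.

\begin{prop}\label{prop:control}
There are $\sigma>0$, nonempty compact sets $Z\subset L$ and $\mathscr C\subset\Omega_b$, a nonempty open set $\mathscr O\subset G$ and a neighborhood $\mathscr U$ of $e$ in $G$ with the following property. For every $z\in Z$, there is a relation $E(z)$ such that
\[p\in\mathscr C\qquad\text{and}\qquad z\,\ell(p)\,a_\sigma\in Z\]
for all $h\in E(z)$, $g\in\mathscr O$ and $p\in\mathscr Ug^{-1}hg$.
\end{prop}

\begin{proof}
Put $r=|\Delta|$, $\eps=\delta/(6r)$ and $\sigma=\eps/\|b\|$. Using Proposition \ref{prop:coordinate}, fix one pair $(g,E)$ for each of the $2r$ choices of $(\alpha,\varsigma)$.

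\medskip\noindent{\bf Claim 1.} There is $R>0$ such that for every $w\in\fa$ with $\|w\|\leq R$, one of these pairs satisfies $\|w+\beta(g^{-1}hg)\|\leq R-3\eps$ for all $h\in E$.

\medskip
Choose $\alpha$ with $|\chi_\alpha(w)|\geq\|w\|/\sqrt r$, and $\varsigma$ with $\varsigma\chi_\alpha(w)\leq0$. Then $y=\beta(g^{-1}hg)$ satisfies
\[\|y\|\leq D+\eps\sqrt r,\qquad\langle w,y\rangle\leq\Big(-\frac\delta{\sqrt r}+\eps\sqrt r\Big)\|w\|\leq-5\eps\|w\|.\]
So there is $R_0$ such that $\|w+y\|\leq\|w\|-3\eps$ whenever $\|w\|\geq R_0$. We may take $R=R_0+D+\eps\sqrt r+3\eps$.

\medskip
Choose $v_0\in\fa$ such that $\alpha(v_0)$ is very large for all the simple roots $\alpha$ that vanish on $b$, and put
\[Z=\{z\in L\mid\|\kappa(z)-v_0\|\leq R\}.\]
Let $p$ be one of the finitely many elements $g^{-1}hg$ above. We can write $\ell(p)=\bar u\mu e^{\beta(p)}u$ with $\bar u\in\oV\cap L$, $\mu\in M$ and $u\in V\cap L$. Then
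\[e^{v/2}\ell(p)e^{v/2}=(e^{v/2}\bar ue^{-v/2})\,\mu e^{v+\beta(p)}\,(e^{-v/2}ue^{v/2}).\]
For $\|v-v_0\|\leq R$, the two outer factors are as close to $e$ as we wish. So $v_0$ can be chosen such that
\begin{equation}\label{eq:cartan}
\|\kappa(e^{v/2}\ell(p)e^{v/2})-v-\beta(p)\|\leq\eps\qquad\text{whenever }\|v-v_0\|\leq R.
\end{equation}

For $z\in Z$, let $\mathscr G_z$ be the set of $g\in G$ for which there is a relation $E$ with $g^{-1}Eg\subset\Omega_b$ and $z\,\ell(g^{-1}Eg)\,a_\sigma\subset\operatorname{int}Z$.

\medskip\noindent{\bf Claim 2.} The set $\mathscr G_z$ is nonempty.

\medskip
Write $z=k_1e^vk_2$ with $k_1,k_2\in K\cap L$ and $v=\kappa(z)$. Take the pair $(g,E)$ given by Claim 1 for $w=v-v_0$, and put $c=k_2^{-1}e^{-v/2}\in L$. For $h\in E$ and $p=g^{-1}hg$, we have
\[z\,\ell(cpc^{-1})\,a_\sigma=k_1e^{v/2}\ell(p)e^{v/2}k_2\,a_\sigma.\]
By \eqref{eq:cartan}, the Cartan projection of this element is at distance at most $(R-3\eps)+\eps+\eps$ from $v_0$. Hence $gc^{-1}\in\mathscr G_z$.

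\medskip
The set $\mathscr G_z$ is open and left $\Gamma$-invariant. It is also right $a_t$-invariant, because $\ell(a_{-t}pa_t)=\ell(p)$. Therefore, any $g_*\in G$ whose $a_t$-orbit is dense in $X$ belongs to all the sets $\mathscr G_z$. For each $z$, choose a relation witnessing that $g_*\in\mathscr G_z$. The required inclusions persist when $z$ and the elements $g_*^{-1}hg_*$ are slightly perturbed. By compactness of $Z$, finitely many relations suffice. We take for $\mathscr O$ and $\mathscr U$ small neighborhoods of $g_*$ and $e$.
\end{proof}

We now insert these relations along an orbit. Denote by $B(\rho)$ the closed $d_G$-ball of radius $\rho$ around $e$.

\begin{lem}\label{lem:shadow}
There are constants $T_0>2\sigma$ and $C,c>0$ with the following property. Let $g\in G$, $\gamma\in\Gamma$ and $t>0$. Let $\mathscr T\subset(0,t)$ be a $T_0$-separated set such that $ga_s\in\Gamma\mathscr O$ for all $s\in\mathscr T$. Put $n=|\mathscr T|$ and $j(s)=|\mathscr T\cap[0,s]|$. Then there are $g'\in G$ and $\theta_0=e,\theta_1,\dots,\theta_n\in\Gamma$ such that $\deg(\theta_n\gamma)\geq\deg(\gamma)$ and
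\begin{equation}\label{eq:shadow}
g'a_{s-\sigma j(s)}\in\theta_{j(s)}\,ga_s\,B\big(Ce^{-c\dist(s,\mathscr T)}\big)\,Z^{-1}\qquad\text{for all }s\in[0,t].
\end{equation}
\end{lem}

\begin{proof}
Let $\mathscr C^-\subset\oV_b$ and $\mathscr C^+\subset V_b$ be compact sets containing the outer components of the elements of $\mathscr C$. Choose $T_0>2\sigma$ such that $a_{-\tau}\mathscr C^+a_\tau\subset\mathscr U$ for all $\tau\geq T_0$. Write $\mathscr T=\{s_1<\dots<s_n\}$ and $s_0=0$. We construct $\theta_j\in\Gamma$, $g_j\in G$, $z_j\in Z$ and $u_j\in V_b$ such that
\begin{equation}\label{eq:induction}
\theta_j\,ga_{s_j}=g_j\,a_{s_j-j\sigma}\,z_j\,u_j.
\end{equation}
We start with any $z_0\in Z$, and $\theta_0=u_0=e$, $g_0=gz_0^{-1}$. We will have $u_j\in\mathscr C^+$ for $j\geq1$.

Suppose that step $j-1$ is done. Write $ga_{s_j}=\gamma_j\omega$ with $\gamma_j\in\Gamma$ and $\omega\in\mathscr O$. By bi-invariance, $\theta_{j-1}\gamma$ lies in the closure of $\theta_{j-1}\gamma_jE(z_{j-1})\gamma_j^{-1}\gamma$. By \eqref{eq:max}, we may choose $h\in E(z_{j-1})$ such that
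\[\theta_j=\theta_{j-1}\gamma_jh\gamma_j^{-1}\qquad\text{satisfies}\qquad\deg(\theta_j\gamma)\geq\deg(\theta_{j-1}\gamma).\]
Put $\tau=s_j-s_{j-1}$ and $t_j=s_j-(j-1)\sigma$. Then
\[\theta_jga_{s_j}=g_{j-1}a_{t_j}z_{j-1}\,p,\qquad\text{where }p=(a_{-\tau}u_{j-1}a_\tau)\,\omega^{-1}h\omega\in\mathscr U\omega^{-1}h\omega.\]
By Proposition \ref{prop:control}, we have $p=\bar u_j\ell(p)u_j$ with $\bar u_j\in\mathscr C^-$ and $u_j\in\mathscr C^+$, and $z_j=z_{j-1}\ell(p)a_\sigma$ lies in $Z$. So \eqref{eq:induction} holds with
\[g_j=g_{j-1}\,a_{t_j}\bar v_ja_{-t_j},\qquad\bar v_j=z_{j-1}\bar u_jz_{j-1}^{-1}.\]
The elements $\bar v_j$ stay in a fixed compact subset of $\oV_b$.

Put $g'=g_n$. Let $s\in[0,t]$, $j=j(s)$ and $s'=s-j\sigma$. By \eqref{eq:induction},
\[g'a_{s'}=\theta_jga_s\cdot(a_{s_j-s}u_j^{-1}a_{s-s_j})\cdot z_j^{-1}\cdot\prod_{i=j+1}^n a_{t_i-s'}\bar v_ia_{s'-t_i}.\]
The factor in parentheses is trivial if $j=0$, and is exponentially close to $e$ in terms of $s-s_j$ otherwise. We have $t_{j+1}-s'=s_{j+1}-s$ and $t_{i+1}-t_i\geq T_0/2$. Summing a geometric series, the last product is exponentially close to $e$ in terms of $s_{j+1}-s$. As $Z$ is compact, this gives \eqref{eq:shadow}.
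\end{proof}

\section{Sublinear growth of the degree}\label{sec:growth}

\subsection{Typical elements}

We keep the assumptions of Section \ref{sec:relations}. We apply the constructions of Section \ref{sec:exponents} to $f=\deg$.

\begin{thm}\label{thm:typical}
We have $\lambda(m,b)=0$ for every $b\in\fa$.
\end{thm}

\begin{proof}
Every vector of $\fa$ is a sum of singular vectors, so we may assume that $b$ is singular. We use the notation of Proposition \ref{prop:control} and Lemma \ref{lem:shadow}, and we put $\lambda=\lambda(m,b)$.

We first specify the times at which relations are inserted. Let $O\subset X$ be the image of $\mathscr O$. Choose compact balls $B_i\subset X$ of positive radius, $i\geq1$, such that every nonempty open set contains $B_i$ for infinitely many $i$. We take them so small that
\[O'=O\setminus\bigcup_{i\geq1}B_i\,a_{[-i,i]}\]
has positive measure. For positive integers $i$ and $R$, put
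\[X_{i,R}=\{y\in X\mid ya_{[-R,R]}\cap B_i=\emptyset\}.\]
By ergodicity, $m(X_{i,R})\to0$ as $R\to\infty$.

By the theorems of Birkhoff and Kingman, there is $x=\Gamma g$ with the following properties: its forward orbit is equidistributed, it visits $O'$ and each $X_{i,R}$ with the expected frequency, and $F(x,a_t)/t\to\lambda$. Let $\mathscr T$ be a maximal $T_0$-separated subset of $\{s>0\mid xa_s\in O'\}$. Its lower density is at least $\rho=m(O')/(2T_0)>0$. By the definition of $O'$,
\begin{equation}\label{eq:protected}
xa_s\in B_i\quad\Longrightarrow\quad\dist(s,\mathscr T)\geq i.
\end{equation}

Choose $t_n\to\infty$ and $\gamma_n\in\Gamma$ with $d_G(ga_{t_n},\gamma_n)\leq1$. Apply Lemma \ref{lem:shadow} to $g$, $\gamma_n$, $t_n$ and $\mathscr T\cap(0,t_n)$. We obtain $g_n'\in G$, and we put $x_n'=\Gamma g_n'$. Write $\phi(s)=s-\sigma j(s)$ and $t_n'=\phi(t_n)$. For $n$ large,
\begin{equation}\label{eq:gain}
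t_n/3\leq t_n'\leq(1-\sigma\rho)t_n+o(t_n).
\end{equation}
By \eqref{eq:shadow} at $s=0$ and $s=t_n$, the element $g_n'$ is at bounded distance from $e$. Likewise, $g_n'a_{t_n'}$ is at bounded distance from an element of $\Gamma$ whose degree is at least $\deg(\gamma_n)$. Therefore
\begin{equation}\label{eq:compare}
F(x,a_{t_n})\leq\deg(\gamma_n)+O(1)\leq F(x_n',a_{t_n'})+O(1).
\end{equation}

Consider the measures $\nu_n=\frac1{t_n'}\int_0^{t_n'}\delta_{x_n'a_s}\rd s$. The map $\phi$ is a piecewise translation, and $\phi([0,t_n])$ contains $[0,t_n']$. So for every Borel set $Y\subset X$,
\begin{equation}\label{eq:dominate}
\nu_n(Y)\leq\frac3{t_n}\operatorname{Leb}\{s\in[0,t_n]\mid x_n'a_{\phi(s)}\in Y\}.
\end{equation}
By \eqref{eq:shadow}, the point $x_n'a_{\phi(s)}$ is at bounded distance from $xa_s$. Hence the sequence $(\nu_n)$ is tight. Passing to a subsequence, it converges to an $a_t$-invariant probability measure $\nu$.

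\medskip\noindent{\bf Claim.} We have $\nu(Y)=0$ for every proper closed $L$-invariant subset $Y\subset X$.

\medskip
Choose $i$ such that $B_i\,B(Ce^{-ci})$ is disjoint from $Y$. Since $Y$ is $L$-invariant, it is also disjoint from the compact set $\mathscr K=B_i\,B(Ce^{-ci})\,Z^{-1}$. For $R\geq T_0$, the set
\[Y_R=\{y\in X\mid ya_{[-2R,2R]}\cap\mathscr K=\emptyset\}\]
is open and contains $Y$. Let $s\in[R,t_n-R]$ be such that $xa_s\notin X_{i,R}$. Then $xa_r\in B_i$ for some $r$ with $|r-s|\leq R$. By \eqref{eq:protected} and \eqref{eq:shadow}, we get $x_n'a_{\phi(r)}\in\mathscr K$. Since $|\phi(r)-\phi(s)|\leq2R$, it follows that $x_n'a_{\phi(s)}\notin Y_R$. Now \eqref{eq:dominate} gives
\[\nu(Y)\leq\nu(Y_R)\leq\liminf_n\nu_n(Y_R)\leq3m(X_{i,R}).\]
Letting $R\to\infty$ proves the claim.

\medskip
By Lemma \ref{lem:nonsingular}, we have $\lambda(\nu,b)\leq\lambda$. By Lemma \ref{lem:usc}(ii), we deduce that $F(x_n',a_{t_n'})\leq\lambda t_n'+o(t_n)$. Combining this with \eqref{eq:compare} and \eqref{eq:gain} yields $\lambda\leq(1-\sigma\rho)\lambda$. Hence $\lambda=0$.
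\end{proof}

\subsection{From typical elements to all elements}

The next statement concerns arbitrary length functions, and is essentially due to Brown, Fisher and Hurtado. We give a direct proof for uniform lattices and deduce the non-uniform case from their work.

\begin{thm}\label{thm:uniform}
Let $f$ be a length function on $\Gamma$ such that $\lambda(m,b)=0$ for all $b\in\fa$. Then $f(\gamma)=o(|\gamma|)$ as $|\gamma|\to\infty$.
\end{thm}

We need the following observation.

\begin{lem}\label{lem:stabilizer}
Let $\nu$ be a probability measure on $X$, invariant under a closed connected subgroup $J<G$. Let $S$ be as in Theorem \ref{thm:ratner}. Then $\nu^S$ is invariant under both $J$ and $S$.
\end{lem}

\begin{proof}
Invariance under $S$ is clear. Fix $g\in G$. For each $H\in\mathscr H$, the set of $h\in J$ such that $ghSh^{-1}g^{-1}\subset H$ is analytic, so it is null or equal to $J$. As $\mathscr H$ is countable, the map $h\mapsto H_{gh}$ is almost everywhere equal to a constant $\widehat H_g$. We have $\widehat H_{gh}=\widehat H_g$ for all $h\in J$. So the homogeneous measure $\widehat\eta_x$ on $\Gamma\backslash\Gamma\widehat H_gg$, where $x=\Gamma g$, depends $J$-equivariantly on $x$. By Fubini's theorem and the $J$-invariance of $\nu$, we have $\eta_x=\widehat\eta_x$ for $\nu$-almost every $x$. Hence $\nu^S=\int\widehat\eta_x\rd\nu(x)$ is $J$-invariant.
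\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
Assume by contradiction that $f(\gamma_n)\geq c|\gamma_n|$ for some $c>0$ and some sequence $\gamma_n\to\infty$.

Firstly, assume that $X$ is compact. Write $\gamma_n=k_ne^{t_nb_n}k_n'$ with $k_n,k_n'\in K$, $t_n>0$ and $\|b_n\|=1$. We may assume that $b_n\to b$. Then $\liminf_nF(\Gamma k_n,e^{t_nb})/t_n>0$. Lemma \ref{lem:usc}(ii) provides an $\exp(\R b)$-invariant measure with positive exponent. Averaging it over F{\o}lner sets of $A$ and using Lemma \ref{lem:usc}(i), we obtain an $A$-invariant probability measure $\nu$ with $\lambda(\nu,\cdot)\neq0$. Among all such measures, choose $\nu$ so that the identity component $J$ of its stabilizer has maximal dimension.

Let $b'$ be singular with $\lambda(\nu,b')>0$. By \eqref{eq:average} and Lemma \ref{lem:stabilizer}, the measure $\nu^{S_{b'}}$ has a nonzero exponent and is invariant under $J$ and $S_{b'}$. By maximality, $S_{b'}\subset J$.

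For every root $\alpha$, each vector of $\ker\alpha$ is a sum of singular vectors lying in $\ker\alpha$. So either $U_\alpha\subset J$, or $\lambda(\nu,\cdot)$ vanishes on $\ker\alpha$. The second case cannot occur for two non-proportional roots, because their kernels span $\fa$. Thus there is a root $\alpha_0$ such that the Lie algebra of $J$ contains $\fg_\alpha$ for all $\alpha$ not proportional to $\alpha_0$. These root spaces generate a nonzero subalgebra that is normalized by $\fg_0$ and by every root space, hence an ideal. So $\nu$ is invariant under a non-trivial connected normal subgroup of $G$. By irreducibility, $\nu=m$, which is a contradiction.

Secondly, assume that $X$ is not compact. We use \cite[Theorem D]{BFH21}, which states the following for a higher rank lattice $\Gamma$. Consider a continuous action of $\Gamma$ on a compact metric space $Y$ and a continuous finite dimensional linear cocycle over it. If the cocycle does not have uniform subexponential growth, then the suspension of $Y$ carries an $A$-invariant probability measure that projects to the Haar measure, and for which some element of $A$ has positive average top Lyapunov exponent.

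Let $Y$ be the compact space of functions $\zeta:\Gamma\to\R$ such that $\zeta(e)=0$ and $\zeta(x)-\zeta(y)\leq f(x^{-1}y)$ for all $x,y\in\Gamma$. The group $\Gamma$ acts on $Y$ by $(\gamma\zeta)(x)=\zeta(\gamma^{-1}x)-\zeta(\gamma^{-1})$. The formula $\mathscr A(\gamma,\zeta)=e^{\zeta(\gamma^{-1})}$ defines a continuous one dimensional cocycle. We have $\max_\zeta\mathscr A(\gamma,\zeta)=e^{f(\gamma)}$, the maximum being attained at $\zeta(x)=f(x^{-1})$. So $\mathscr A$ does not have uniform subexponential growth.

Compute the positive Lyapunov exponent along the return times to a compact subset of $X$. We find $b\in\fa$ and a set of points $\Gamma g$ of positive Haar measure with the following property: for some $t_n\to\infty$ and some $\gamma_n'\in\Gamma$ at bounded distance from $ge^{t_nb}$, the sequence $\max(f(\gamma_n'),f(\gamma_n'^{-1}))/t_n$ is bounded away from $0$. Kingman's theorem, applied to $d(g,ge^{tb})$ and to $d(ge^{tb},g)$, gives $\lambda(m,b)>0$ or $\lambda(m,-b)>0$. This is again a contradiction.
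\end{proof}

\section{Proofs of the main results}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Consider a bi-invariant matroid that is not free. If $\cl(\emptyset)\neq\emptyset$, then $\cl(\emptyset)=\Gamma$ by invariance, and we are done. Otherwise, Theorems \ref{thm:typical} and \ref{thm:uniform} show that $\deg(\gamma)=o(|\gamma|)$. So there is $n_0$ such that $\deg(\gamma)<|\gamma|$ whenever $|\gamma|>n_0$. This means that $\Gamma_n\subset\cl(\Gamma_{n-1})$ for all $n>n_0$. By induction, $\Gamma=\cl(\Gamma_{n_0})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $I\subset k[\Gamma]$ be a nonzero two-sided ideal. For $E\subset\Gamma$, put
\[\cl(E)=\Gamma\cap\big(\operatorname{span}_k(E)+I\big).\]
This is a matroid. It is bi-invariant because $I$ is two-sided, and it is not free because $I\neq0$. By Theorem \ref{thm:C}, the quotient $k[\Gamma]/I$ is spanned by the image of a finite subset of $\Gamma$.
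\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
(i) Apply Theorem \ref{thm:A} to the kernel of $\pi$ in $k[\Gamma]$.

(iii) Finite dimensional complex representations of $\Gamma$ are completely reducible \cite[Theorem IX.6.15]{Ma91}. So every finite dimensional quotient of $\C[\Gamma]$ is semisimple, and its zero ideal is a finite intersection of kernels of irreducible representations. By Theorem \ref{thm:A}, this applies to the quotient by any nonzero ideal. Conversely, such an intersection has finite codimension, so it is nonzero.

(ii) Extend $\varphi$ linearly to a trace on $k[\Gamma]$. The set $I=\{x\mid\varphi(xy)=0\text{ for all }y\in k[\Gamma]\}$ is a two-sided ideal, and the span of the translates of $\varphi$ is isomorphic to $k[\Gamma]/I$. So the dichotomy follows from Theorem \ref{thm:A}. If $k=\C$ and $I\neq0$, then $\varphi$ is a trace on the semisimple algebra $\C[\Gamma]/I$, and is therefore a linear combination of traces of its irreducible representations.
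\end{proof}

\begin{rem}
Theorem \ref{thm:C} applies equally to twisted group algebras, and more generally to any crossed product $\mathscr D*\Gamma$ over a division ring $\mathscr D$. Indeed, left linear dependence over $\mathscr D$ modulo a two-sided ideal is a bi-invariant matroid on $\Gamma$. So every nonzero two-sided ideal of $\mathscr D*\Gamma$ has finite codimension over $\mathscr D$.
\end{rem}

\begin{rem}\label{rem:charp}
Besides the normal subgroup theorem, Theorem \ref{thm:A} contains Margulis' theorem that every representation $\pi:\Gamma\to\GL_n(k)$ over a field of characteristic $p>0$ has finite image. Indeed, $\Gamma$ contains a nonabelian free group, so $\F_p[\Gamma]$ satisfies no polynomial identity, whereas $\mathrm M_n(k)$ does. Hence $\pi$ is not injective on $\F_p[\Gamma]$, and the ring $\pi(\F_p[\Gamma])$ is finite.

The same argument, applied to the adjoint representation of $\PSL_3(\F_p[t])$, shows that the group algebra of this group over $\F_p$ has an infinite dimensional proper quotient. So the analogue of Theorem \ref{thm:A} fails in the defining characteristic. The step of the proof that breaks down is Proposition \ref{prop:coordinate}. Over a non-Archimedean field, the functions $\log|\psi_\alpha|$ are locally constant on $\Omega$, and small deformations of the flags cannot make $\Sigma_\alpha$ injective.
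\end{rem}

\end{document}
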